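\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\oF}{\overline{F}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oQp}{\overline{\mathbb{Q}}_p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
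\theoremstyle{definition}
\newtheorem{example}[pr]{Example}
\newtheorem{question}[pr]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Galois representations in $\pi_1$ of a hyperbolic curve]{Galois representations in the fundamental group of an arbitrary hyperbolic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any hyperbolic curve over a number field, proper or not. We prove that, up to Tate twist, the semi-simple Galois representations attached to all abelian varieties, all modular forms and all finite \'etale covers of moduli spaces of curves are subquotients of the ring of functions on the pro-algebraic fundamental group of $X$. The argument also gives a new proof that the outer Galois action on the fundamental group of $X$ is faithful.
\end{abstract}

\maketitle

\section{Introduction}

Belyi's theorem \cite{belyi} implies that the Galois group $G_F$ of a number field $F$ acts faithfully, by outer automorphisms, on the geometric fundamental group of $\bP^1\setminus\{0,1,\infty\}$. The same is true for every hyperbolic curve. This was proved by Matsumoto \cite{matsumoto} for affine curves and by Hoshi and Mochizuki \cite{hm} for proper ones.

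Petrov \cite{petrov} found a far-reaching strengthening of Belyi's result. Fix a prime $p$, and for a pointed curve $(X,x)$ over $F$ put
\[
\cO(X,x):=\bQ_p[\pi_1^{\mathrm{pro-alg}}(X_{\oF},x)]^{G_F-\mathrm{fin}}.
\]
This is the ring of those regular functions on the pro-algebraic completion of the geometric fundamental group whose Galois orbit spans a finite-dimensional space. We say that a representation of $G_F$ \emph{appears} in $\cO(X,x)$ if it is a subquotient. Petrov proved that every semi-simple representation coming from geometry appears when $X=\bP^1\setminus\{0,1,\infty\}$ and $x$ is tangential. Ayoub \cite{ayoub} proved a related faithfulness theorem for the motivic Galois group. Recently Buonerba \cite[Theorem 16.1]{buonerba} found the cohomology of all smooth projective varieties among the functions on the fundamental group of any \emph{universal} curve, that is, a curve whose finite \'etale covers dominate all curves over $\overline{\bQ}$. He also proved that Galois covers of $\bP^1$ of genus at least $2$ are universal.

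These results start from finite \'etale covers of $X$ that map onto prescribed curves. Whether such covers exist for an arbitrary $X$ is a problem of Bogomolov and Tschinkel \cite{bt} which, as far as we know, is open. In this paper we treat \emph{every} hyperbolic curve, by a method that does not need them.

Let $\cT_F$ be the class of semi-simple $\bQ_p$-representations of $G_F$ whose irreducible constituents are subquotients of groups $H^i(Y_{\oF},\bQ_p(j))$, where $Y$ is a finite \'etale cover of some $\cM_{0,n,F}$. This class is large:

\begin{pr}\label{intro class}
The class $\cT_F$ is closed under tensor products and duals. It contains the representations with finite image, the representations attached to modular eigenforms, and the semi-simplified cohomology of abelian varieties, of finite \'etale covers of configuration spaces of smooth curves, and of finite \'etale covers of $\cM_{g,n}$ for all $g$ and $n$.
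\end{pr}

Every irreducible member of $\cT_F$ is pure. We normalize weights so that $\bQ_p(-1)$ has weight $2$. Our main result is the following.

\begin{thm}\label{main}
Let $(X,x)$ be any pointed hyperbolic curve over a number field $F$.
\begin{enumerate}[(i)]
\item Every $V\in\cT_F$ whose weights are at least $2$ appears in $\cO(X,x)$. So does every representation with finite image.
\item If $x$ is a tangential base point, then every $V\in\cT_F$ appears in $\cO(X,x)$.
\item If $Y\to\cM_{0,d+3,F}$ is finite \'etale and $d+2j\geq 2$, then $H^d(Y_{\oF},\bQ_p(-j))$ appears in $\cO(X,x)$, without semi-simplification.
\end{enumerate}
\end{thm}

For instance, the fundamental group of any one curve of genus $100$ contains $H^1(A_{\oF},\bQ_p(-1))$ for every abelian variety $A$ over $F$, and the representation of every cuspidal eigenform of weight at least $3$. By (iii) it also contains the mixed representation $H^1(C_{\oF},\bQ_p(-1))$ for every smooth affine curve $C$.

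Some condition on weights is necessary in (i), since negative weights never appear at a rational base point \cite[Corollary 9.2]{petrov}. We do not determine what happens in weights $0$ and $1$. We also do not prove that $\cT_F$ contains all semi-simple representations coming from geometry; see Section \ref{questions}. The theorems of Matsumoto and Hoshi--Mochizuki are not used in the proof, and we recover them over number fields in Theorem \ref{faithful}.

The following example shows how a curve unrelated to $X$ can enter a local system on $X$.

\begin{example}\label{intro example}
Let $X$ be proper. Take a finite \'etale cover of the space of triples $(x_0,x_1,x_2)$ of distinct points of $X$, and view it as a family of surfaces parametrized by $x_0$. Each surface covers $X\times X$, with branching along three curves through the point $(x_0,x_0)$. After blowing up this point, we find over the exceptional line a cover $C$ of $\bP^1$ branched at three points. It does not vary with $x_0$, and we can arrange that it dominates any given curve over $\overline{\bQ}$. Taking residues maps $H^2$ of the open surface to $H^1(C)(-1)$.
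\end{example}

This alone says nothing about $\cO(X,x)$. A local system $L$ has the same matrix coefficients as $L\otimes W$ for any constant $W\neq 0$, so a constant piece of a local system can be invisible to the fundamental group. The main step is to rule this out. We obtain local systems on $X$ from finite local systems on configuration spaces by integrating out one point at a time, twisting at each step by a generic character of $\pi_1(X)$. Proposition \ref{step} shows that each step preserves the property of having a unique irreducible subobject, which occurs with multiplicity one. Its proof reduces to generic vanishing on the Jacobian, through the difference map $(y,y')\mapsto y-y'$. This map is quasi-finite off the diagonal precisely when the genus is at least $2$. Linear algebra (Lemma \ref{coefficients}) then locates the desired representations among matrix coefficients, after a finite extension of $F$. The extension is removed in Section \ref{artin}.

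Finding $\bP^1\setminus\{0,1,\infty\}$ inside configuration spaces is the basic idea of \cite{matsumoto} and \cite{hm}. Our twisted direct image is a relative of the Long--Moody construction \cite{long} and of Katz's middle convolution \cite{katz}. The use of a generic character to force large monodromy is due to Lawrence and Sawin \cite{ls}. Landesman, Litt and Sawin \cite{lls} obtained big monodromy for Kodaira--Parshin families of large genus by Hodge theory. The use of cocycles in Lemma \ref{coefficients} follows \cite[Proposition 7.1]{petrov}.

{\bf Notation.} A pointed curve is a smooth geometrically connected curve with a rational point or a rational tangential base point. We fix an embedding $\oF\subset\bC$ and an isomorphism $\oQp\simeq\bC$. Cohomology is always taken over $\oF$. We write $\Conf_m(C)$ for the space of ordered $m$-tuples of distinct points of $C$, and $U=\bP^1\setminus\{0,1,\infty\}$, so that $\cM_{0,d+3}=\Conf_d(U)$. A local system is \emph{finite} if its monodromy group is finite. Finite local systems over $\oF$, and maps between them, descend to finite local systems and maps over some finite extension of $F$. In Sections \ref{direct images}--\ref{genus zero} we enlarge $F$ for this purpose without comment, and use coefficients $\oQp$.

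\section{Matrix coefficients}

For a pointed curve $(X,x)$ put $\pi=\pi_1^{\text{\'et}}(X_{\oF},x)$ and $\Pi=\pi\rtimes G_F$. The ring $\cO(X,x)$ consists of the matrix coefficients of $\pi$ in continuous representations of $\Pi$ \cite[Lemma 2.8]{petrov}. It is unchanged by finite extensions of $F$, and $\Pi$ acts on it by conjugation. If $E$ is a $\oQp$-representation of $\Pi$ and $\cA\subset\End(E)$ is the span of the image of $\pi$, then $\cA^\vee$ is a $\Pi$-subrepresentation of $\cO(X,x)\otimes\oQp$.

Let $V$ be a $\oQp$-representation of an open subgroup of $G_F$. We say that $V$ \emph{appears virtually} for $X$ if it is a subquotient of $\cO(X,x)\otimes\oQp$ as a representation of some open subgroup of $\Pi$, acting on $V$ through $\Pi\to G_F$.

\begin{lm}\label{covers}
Let $(X',x')\to(X,x)$ be a finite \'etale map of pointed curves over a finite extension of $F$, and let $\oX'$ be the smooth compactification of $X'$. There are embeddings $\cO(\oX',x')\subset\cO(X',x')\subset\cO(X,x)$, equivariant for the arithmetic fundamental group of $X'$. In particular, a representation that appears virtually for $\oX'$ appears virtually for $X$.
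\end{lm}

\begin{proof}
The first map is pullback along a surjection of fundamental groups. The second is extension by zero from an open subgroup, which turns matrix coefficients into matrix coefficients of the induced representation.
\end{proof}

\begin{lm}\label{coefficients}
Let $L$ and $A$ be $\oQp$-representations of $\Pi$, with $A$ irreducible under $\pi$. Suppose that $L$ has a unique irreducible $\pi$-subrepresentation $S$, that $S$ has multiplicity one among the composition factors of $L|_\pi$, and that $S|_\pi\not\simeq A|_\pi$. Put
\[
I=\operatorname{im}\big(\Ext^1_\pi(L,A)\to\Ext^1_\pi(S,A)\big).
\]
Then the representation $L\otimes A^\vee\otimes I$ of $\Pi$ is a subquotient of $\cO(X,x)\otimes\oQp$.
\end{lm}

\begin{proof}
Let $Z$ be the space of continuous $1$-cocycles of $\pi$ with values in $\Hom(L,A)$. It is a finite-dimensional representation of $G_F$. The tautological cocycle defines an extension of representations of $\Pi$
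\[
0\to A\otimes Z^\vee\to E\to L\to 0.
\]
Explicitly, $E=L\oplus\Hom(Z,A)$ as a representation of $G_F$, and $\gamma\in\pi$ sends $(l,\varphi)$ to the pair consisting of $\gamma l$ and $c\mapsto\gamma\varphi(c)+c(\gamma)(\gamma l)$. Let $\cA\subset\End(E)$ be the span of the image of $\pi$.

The algebra $\End(S)$ is a factor of the maximal semi-simple quotient of $\cA$. Lift a rank one idempotent of this factor to an idempotent $e\in\cA$. Since $S$ has multiplicity one in $E$, the operator $e$ has rank one, say $e=v\otimes\lambda$. A $\pi$-subrepresentation of $E$ has $S$ as a composition factor if and only if it contains $v$, and if and only if $\lambda$ is non-zero on it. Hence
\[
\cA e\cA=(\cA v)\otimes(\lambda\cA)=\Hom(E/E'',E'),
\]
where $E'$ is the smallest $\pi$-subrepresentation having $S$ as a composition factor and $E''$ is the largest one not having it. Both are $\Pi$-stable. Thus $\cA^\vee$ surjects equivariantly onto $(E/E'')\otimes E'^\vee$.

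Every non-zero $\pi$-subrepresentation of $L$ contains $S$, so $E/E''=L$. By Schur's lemma, $E'\cap(A\otimes Z^\vee)=A\otimes T$ for a $G_F$-stable subspace $T\subset Z^\vee$, and $E'/(A\otimes T)$ maps isomorphically onto $S$. Therefore every cocycle in $T^\perp\subset Z$ gives a split extension of $S$ by $A$. So $T^\vee=Z/T^\perp$ surjects onto $I$, and $E'^\vee$ surjects onto $A^\vee\otimes I$.
\end{proof}

\section{Twisted direct images}\label{direct images}

In this section and the next, $X$ is proper of genus $g\geq 2$ and $X_m=\Conf_m(X)$. Coordinate projections between these spaces are topological fiber bundles. Rank one local systems $\chi$ on $X(\bC)$ form an algebraic torus, in which those of finite order are Zariski dense. A statement holds for \emph{generic} $\chi$ if it holds outside a proper Zariski closed subset. We write $\chi(y)$ for the pullback of $\chi$ along a coordinate $y$.

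We use the generic vanishing theorem of Kr\"amer and Weissauer \cite[Theorem 1.1]{kw}: if $P$ is a perverse sheaf on a complex abelian variety $J$, then $H^i(J,P\otimes\chi)=0$ for $i\neq0$ and generic $\chi$.

\begin{lm}\label{vanishing}
Let $R$ be a local system on $X_k(\bC)$, and let $q=(y,y'):X_k\to X_2$ be the projection onto two of the coordinates. For generic $\chi$, the group $H^i(X_k,R\otimes\chi(y)\otimes\chi(y')^{-1})$ vanishes for $i\leq1$. If $q_*R=0$, it also vanishes for $i=2$.
\end{lm}

\begin{proof}
By the Leray spectral sequence of $q$, it suffices to prove the vanishing for $k=2$ and $i\leq 1$. Let $J$ be the Jacobian and let $\delta:X_2\to J$ be given by $\delta(y,y')=[y-y']$, so that $\delta^*\chi=\chi(y)\otimes\chi(y')^{-1}$. If two different points $(y,y')$ and $(z,z')$ have the same image, then $y+z'$ and $z+y'$ are distinct linearly equivalent divisors. In that case $X$ is hyperelliptic, and $z',z$ are the conjugates of $y,y'$. So $\delta$ is quasi-finite. Hence $R\delta_*R[2]$ lies in perverse degrees $\geq0$ \cite[2.2.5]{bbd}. Now apply generic vanishing to its perverse cohomology sheaves.
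\end{proof}

For $m\geq1$, give $X_{m+1}$ the coordinates $x_0,\dots,x_m$, and let $f:X_{m+1}\to X_m$ forget $x_m$. For a local system $M$ on $X_{m+1}$ define local systems on $X_m$ by
\[
\Phi_*M=R^1f_*(M\otimes\chi(x_m)),\quad \Phi_!M=R^1f_!(M\otimes\chi(x_m)),\quad \Phi_{!*}M=\operatorname{im}(\Phi_!M\to\Phi_*M).
\]
The fibers of $f$ are affine curves whose fundamental groups surject onto that of $X$. So for all but finitely many $\chi$, the complex $Rf_*(M\otimes\chi(x_m))$ is concentrated in degree $1$, and $\Phi_*$ is exact on subquotients of $M$.

\begin{lm}\label{homs}
Let $M,M'$ be local systems on $X_{m+1}(\bC)$ and $N$ a local system on $X_m(\bC)$. Assume that no non-zero sub-local system of $M$ extends to $X_m\times X$. Then for generic $\chi$:
\begin{enumerate}[(i)]
\item $\Hom(N\otimes\chi(x_i),\Phi_*M)=0$ for $0\leq i<m$;
\item $\dim\Hom(\Phi_!M',\Phi_*M)\leq\dim\Hom(M',M)$.
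\end{enumerate}
\end{lm}

\begin{proof}
(i) The group in question is $H^1(X_{m+1},f^*N^\vee\otimes M\otimes\chi(x_m)\otimes\chi(x_i)^{-1})$, which vanishes by Lemma \ref{vanishing}.

(ii) Let $W=X_{m+1}\times_{X_m}X_{m+1}$, and write its points as $(\mathbf{x},y',y)$. Let $R$ be the local system with fibers $\Hom(M'_{(\mathbf{x},y')},M_{(\mathbf{x},y)})$, and put $R_\chi=R\otimes\chi(y)\otimes\chi(y')^{-1}$. Poincar\'e duality along the fibers of $f$ and the K\"unneth formula give
\[
\Hom(\Phi_!M',\Phi_*M)=H^2(W,R_\chi).
\]
The locus $y=y'$ is a smooth divisor isomorphic to $X_{m+1}$, and its complement is $X_{m+2}$. The Gysin sequence reads
\[
\Hom(M',M)\to H^2(W,R_\chi)\to H^2(X_{m+2},R_\chi).
\]
By Lemma \ref{vanishing}, it remains to show that $q_*R=0$ for $q=(y,y'):X_{m+2}\to X_2$.

An element of a stalk of $q_*R$ is a morphism $M'_{(-,y')}\to M_{(-,y)}$ of local systems on $\Conf_m(X\setminus\{y,y'\})$. The source is unramified along the divisors $x_i=y$, so all loops around these divisors act trivially on the image. These loops generate the kernel of $\pi_1(\Conf_m(X\setminus\{y\}))\to\pi_1(X_m)$, which equals the kernel of $\pi_1(X_{m+1})\to\pi_1(X_m\times X)$. The invariants of this normal subgroup in $M$ form a sub-local system that extends to $X_m\times X$. They therefore vanish, and so does the morphism.
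\end{proof}

Call a local system $M$ on $X_{m+1}$ over $F$ \emph{admissible of weight $w$} if the following hold.
\begin{enumerate}[(a)]
\item Its geometric composition factors are of geometric origin in the sense of \cite[6.2.4]{bbd}.
\item Geometrically, $M$ has a unique irreducible sub-local system $M_0$, and $M_0$ has multiplicity one among the composition factors. (By uniqueness, $M_0$ is defined over $F$.)
\item $M$ is mixed of weights $\geq w$, and $M/M_0$ has weights $\geq w+1$.
\item For $1\leq j\leq m$, the local monodromy of $M_0$ around $x_0=x_j$ has an eigenvalue different from $1$.
\end{enumerate}
Weights are those of \cite{weil2}, taken on a model over a ring of $S$-integers. Recall that $R^i$ of a direct image raises a lower bound on weights by $i$.

\begin{pr}\label{step}
Let $m\geq1$ and let $M$ be admissible of weight $w$ on $X_{m+1}$. For generic $\chi$ of finite order, $\Phi_*M$ is admissible of weight $w+1$ on $X_m$.
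\end{pr}

\begin{proof}
Condition (a) is preserved by definition. We show that $S=\Phi_{!*}M_0$ plays the role of $M_0$.

We start with (d). Choose a closed disc in $X(\bC)$ and let $\Sigma$ be its complement. For $1\leq j<m$, take a small loop in $X_m$ around $x_0=x_j$ along which all $m$ points stay inside the disc. On the product of this loop with $\Sigma$, the sheaf $M_0\otimes\chi(x_m)$ is a local system $Q$ on $\Sigma$ with an automorphism $\tau$, the local monodromy of $M_0$. The map $H^1_c(\Sigma,Q)\to H^1(\Sigma,Q)$ factors through the stalk of $S$, compatibly with monodromy along the loop. On a generalized eigenspace of $\tau$ of rank $r$, its source has dimension at least $(2g-1)r$. Its kernel comes from $H^0$ of the boundary circle, so has dimension at most $r$. Hence every eigenvalue of $\tau$ is an eigenvalue of the local monodromy of $S$. The same count, without the loop, shows that $S\neq0$ also when $m=1$.

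Next we prove (b), working geometrically. Let $M'$ be a composition factor of $M$, and let $\jmath:X_{m+1}\to X_m\times X$ be the inclusion. Then $\Phi_{!*}M'$ is the first direct image of $\jmath_*(M'\otimes\chi(x_m))$ under the proper map $X_m\times X\to X_m$. Up to shift, this last sheaf is a simple perverse sheaf of geometric origin. So $\Phi_{!*}M'$ is semi-simple by the decomposition theorem \cite[6.2.5]{bbd}. There is also an exact sequence
\begin{equation}\label{boundary}
0\to\Phi_{!*}M'\to\Phi_*M'\to\bigoplus_{i=0}^{m-1}(R^1\jmath_*M')|_{x_m=x_i}\otimes\chi(x_i).
\end{equation}
Thus every composition factor of $\Phi_*M$ is of one of two kinds:
\begin{itemize}
\item a direct summand of some $\Phi_{!*}M'$, hence a quotient of $\Phi_!M'$;
\item a sheaf $N\otimes\chi(x_i)$, with $N$ in a finite list that does not depend on $\chi$.
\end{itemize}
Every non-zero sub-local system of $M$ contains $M_0$, which is ramified along $x_0=x_m$. So Lemma \ref{homs} applies to $M$ and all these $M'$ and $N$. By part (i), no factor of the second kind admits a non-zero map to $\Phi_*M$. By part (ii), the same holds for the summands of $\Phi_{!*}M'$ when $M'\not\simeq M_0$. Part (ii) also gives
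\[
\dim\End(S)\leq\dim\Hom(\Phi_!M_0,\Phi_*M)\leq1,
\]
so the semi-simple local system $S\subset\Phi_*M$ is irreducible. As $M_0$ occurs once in $M$, we have shown that no other term of a composition series of $\Phi_*M$ is isomorphic to a subobject. This is (b).

For (c), the sheaf $\Phi_*M$ has weights $\geq w+1$ and $\Phi_*(M/M_0)$ has weights $\geq w+2$. On the boundary, $R^1\jmath_*M_0$ is dual to $\jmath_*M_0^\vee(1)$, so it has weights $\geq w+2$ by \cite[1.8.1]{weil2}. By \eqref{boundary}, so does $\Phi_*M_0/S$.
\end{proof}

\section{The small diagonal}

Fix $d\geq1$ and put $n=d+1$. The map
\begin{equation}\label{coordinates}
(x_0,\dots,x_n)\mapsto\Big(x_0,\ x_1-x_0,\ \Big(\frac{x_2-x_0}{x_1-x_0},\dots,\frac{x_n-x_0}{x_1-x_0}\Big)\Big)
\end{equation}
identifies $\Conf_{n+1}(\bA^1)$ with $\bA^1\times\bG_m\times\cM_{0,d+3}$. Let $D\subset X(\bC)$ be a small open disc around $x$. The pure braid group $P=\pi_1(\Conf_{n+1}(D))$ is then $\bZ\times\pi_1(\cM_{0,d+3})$. We regard local systems on $\cM_{0,d+3}$ as representations of $P$ trivial on the first factor.

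\begin{lm}\label{link}
For any two irreducible representations $\rho_1,\rho_2$ of $P$ with finite image, there is an irreducible finite local system $K$ on $X_{n+1}(\bC)$ whose restriction to $P$ contains both.
\end{lm}

\begin{proof}
Put $\Gamma_k=\pi_1(X_k)$ and $P_k=\pi_1(\Conf_k(D))$, and denote profinite completions by hats. We claim that there is $h\in\Gamma_k$ such that, for $u,v\in\widehat P_k$, the equality $uh=hv$ in $\widehat\Gamma_k$ forces $u=v=1$. This is clear for $k=1$.

For $k\geq2$, let $C\subset\Gamma_k$ and $B\subset P_k$ be the kernels of the maps forgetting the last point. They are the fundamental groups of $X$ and of $D$ with $k-1$ punctures. So $C$ is free, and $B$ is a finitely generated subgroup of infinite index in $C$. The map $\widehat C\to\widehat\Gamma_k$ is injective, because $\widehat\Gamma_k$ acts on the center-free group $\widehat C$, extending conjugation. Let $h'\in\Gamma_k$ lift the element found for $k-1$, and put $B'=h'Bh'^{-1}\subset C$.

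The limit sets of $B$ and $B'$ are nowhere dense in the boundary of the free group $C$. Choose $c\in C$ whose two fixed points lie outside both. By ping-pong, $B$ and $c^rB'c^{-r}$ generate their free product for large $r$. Put $h=c^rh'$. By M.~Hall's theorem \cite{hall}, the completion of a finitely generated subgroup of $C$ embeds in $\widehat C$. Applied to this free product, it shows that $\widehat B$ embeds in $\widehat C$ and meets $h\widehat Bh^{-1}$ trivially. If now $uh=hv$, then $u$ and $v$ come from $\widehat B$ by induction, and so $u=v=1$. This proves the claim.

Take $k=n+1$. The map $\widehat P\times\widehat P\to\widehat\Gamma_k$, $(u,v)\mapsto uhv$, is injective. Restriction of locally constant functions is therefore a surjection
\[
\bigoplus_K K\boxtimes K^\vee\twoheadrightarrow C^\infty(\widehat P\times\widehat P)
\]
of representations of $\widehat P\times\widehat P$, where $K$ runs over the irreducible finite representations of $\Gamma_k$. The target contains $\rho_1\boxtimes\rho_2^\vee$, so some $K\boxtimes K^\vee$ does too.
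\end{proof}

\begin{pr}\label{quotient}
Let $K$ be a geometrically irreducible finite local system on $X_{n+1}$, ramified along $x_0=x_j$ for each $j\geq 1$. There is an admissible local system $\Psi$ of weight $n$ on $X$ with a surjection
\[
\Psi\twoheadrightarrow\bigoplus_\rho A_\rho\otimes H^d(\cM_{0,d+3},\rho)(-1).
\]
Here $\rho$ runs over the irreducible local systems on $\cM_{0,d+3}$ that occur in $K|_P$, and each $A_\rho$ is a non-zero finite local system on $X$.
\end{pr}

\begin{proof}
The local system $K$ is admissible of weight $0$. Apply Proposition \ref{step} $n$ times, with successive generic characters $\chi_n,\dots,\chi_1$ of finite order. The result $\Psi$ is admissible of weight $n$. At each step the fibers have cohomological dimension $1$, so $\Psi$ is the $n$-th direct image of $K\otimes\chi_1(x_1)\otimes\dots\otimes\chi_n(x_n)$ along $x_0:X_{n+1}\to X$. Let $\jmath:X_{n+1}\to X^{n+1}$ be the inclusion, and let $\cV$ be the restriction of $R^n\jmath_*K$ to the small diagonal $X\subset X^{n+1}$. Restriction to the small diagonal gives a morphism of sheaves over $F$
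\[
\Psi\to\cV\otimes\chi_1\cdots\chi_n .
\]

On stalks at $x$, this is the restriction in $H^n$ from $\Conf_n(X\setminus\{x\})$ to $\Conf_n(D\setminus\{x\})$. We check that it is onto, one step at a time. Let $Q=M\otimes\chi$ be the local system integrated at some step, and let $\mathbf{x}\subset D$ be the set of remaining points. The cokernel of $H^1(X\setminus\mathbf{x},Q)\to H^1(D\setminus\mathbf{x},Q)$ lies in $H^2_c(X\setminus\overline D,Q)$. This is a group of coinvariants, and it vanishes for all but finitely many $\chi$. Since $H^1(D\setminus\mathbf{x},-)$ is right exact, surjectivity follows by induction.

It remains to describe $\cV$. The formula \eqref{coordinates}, applied in the tangent spaces of $X$, shows that the intersection of $X_{n+1}$ with a tubular neighborhood of the small diagonal is homotopy equivalent, over $X$, to $T^\circ\times\cM_{0,d+3}$. Here $T^\circ$ is the bundle of non-zero tangent vectors. On this product, $K$ is a direct sum of external tensor products of finite local systems. As $\cM_{0,d+3}$ is affine of dimension $d$, the K\"unneth formula gives
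\begin{equation}\label{stalk}
\cV_x=\bigoplus_\rho\Hom_P(\rho,K)\otimes H^1(\bG_m,\oQp)\otimes H^d(\cM_{0,d+3},\rho),
\end{equation}
where $\pi$ acts only on the first factors, through a finite quotient.

For the Galois action, choose an $F$-rational local parameter at $x$. It identifies the henselization of $X^{n+1}$ at $(x,\dots,x)$ with that of $\bA^{n+1}$ at the origin, matching the diagonals. Since $\Conf_{n+1}(\bA^1)$ is a cone, it has the same finite local systems, with the same cohomology, as the complement of the diagonals in this henselization. So an open subgroup of $G_F$ acts on \eqref{stalk} through its natural action on the last two factors. Finally $H^1(\bG_m,\oQp)=\oQp(-1)$, and we take $A_\rho=\Hom_P(\rho,K)\otimes\chi_1\cdots\chi_n$.
\end{proof}

\section{Cohomology of \texorpdfstring{$\cM_{0,n}$}{M(0,n)}}\label{genus zero}

We will apply Lemma \ref{link} to the local system whose cohomology we want and to an auxiliary one that carries a Tate class.

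\begin{lm}\label{tate}
Let $d\geq2$ be even. There are finite rank one local systems $\rho'$ on $\cM_{0,d+3}$, of arbitrarily large geometric order, such that $H^d(\cM_{0,d+3},\rho')$ contains $\oQp(-d/2)$ and such that $\rho'$, as a character of $P$, is non-trivial on the loop around $x_0=x_j$ for each $j\geq1$.
\end{lm}

\begin{proof}
Let $\zeta$ be a root of unity of prime order greater than $3d$. Let $\kappa$ and $\kappa'$ be the rank one local systems on $U$ whose monodromies at $0,1,\infty$ are $(\zeta,\zeta,\zeta^{-2})$ and $(\zeta^{-1},\zeta^2,\zeta^{-1})$. Thus $\kappa'$ is the pullback of $\kappa^{-1}$ under the automorphism exchanging $1$ and $\infty$. The group $H^1(U,\kappa)=H^1_c(U,\kappa)$ is a line, so Poincar\'e duality gives $H^1(U,\kappa)\otimes H^1(U,\kappa')\simeq\oQp(-1)$.

Let $\rho'$ be the restriction of $(\kappa\boxtimes\kappa')^{\boxtimes d/2}$ to $\Conf_d(U)$. By \eqref{coordinates}, its value on the loop around $x_0=x_j$ is $\zeta^{\pm1}$ for $j\geq2$ and $\zeta^{-3d/2}$ for $j=1$. No non-empty product of its $d$ factors is trivial on $U$, as the monodromy at $1$ shows.

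It now suffices to prove the following. Let $\lambda_1,\dots,\lambda_k$ be rank one local systems on $U$ with no trivial non-empty subproduct, and let $\lambda$ be their external product. Then $H^i(\Conf_k(U),\lambda)=0$ for $i<k$, and $H^k(U^k,\lambda)\to H^k(\Conf_k(U),\lambda)$ is injective. We use induction on $k$. The cohomology of $U^k$ is concentrated in degree $k$. The complement of $\Conf_k(U)$ is a union of strata $\Conf_{k-c}(U)$ of codimension $c\geq1$. By purity and induction, such a stratum contributes to cohomology with supports only in degrees $\geq(k-c)+2c>k$. Both assertions follow.
\end{proof}

\begin{pr}\label{virtual}
Let $(X,x)$ be a pointed hyperbolic curve, and let $\rho$ be a geometrically irreducible finite local system on $\cM_{0,d+3}$. If $d+2j\geq2$, then $H^d(\cM_{0,d+3},\rho)(-j)$ appears virtually for $X$.
\end{pr}

\begin{proof}
Some finite \'etale cover of $X$ has a compactification of genus at least $2$. By Lemma \ref{covers} we may therefore assume that $X$ is proper. Write $H(\rho)=H^d(\cM_{0,d+3},\rho)$, which we may assume is non-zero.

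Suppose first that $d\geq2$ is even and $j=1-d/2$. Choose $\rho'\not\simeq\rho$ as in Lemma \ref{tate}, and choose $K$ containing $\rho$ and $\rho'$ as in Lemma \ref{link}. Because it contains $\rho'$, the local system $K$ is ramified along each divisor $x_0=x_i$. Proposition \ref{quotient} gives an admissible $\Psi$ of weight $d+1$ surjecting onto $V\oplus V'$, where
\[
V=A_\rho\otimes H(\rho)(-1),\qquad V'=A_{\rho'}\otimes H(\rho')(-1).
\]
Let $S$ be the irreducible subobject of $\Psi$, and let $L=\ker(\Psi\to V')$. Then $L$ surjects onto $V$, so it is non-zero and contains $S$. Let $A\subset A_{\rho'}$ be geometrically irreducible. It is a geometric composition factor of $\Psi/S$, so it is not isomorphic to $S$, and $\Hom_\pi(A,\Psi)=0$. Hence the connecting map
\[
\Hom_\pi(A,V')\to H^1(X,A^\vee\otimes L)
\]
is injective. Its source contains $H(\rho')(-1)$, and therefore a line $\oQp(-d/2-1)$, of weight $d+2$. The sheaf $L/S$ has weights $\geq d+2$, so $H^1(X,A^\vee\otimes L/S)$ has weights $\geq d+3$. Our line thus lies in the image of
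\[
H^1(X,A^\vee\otimes S)\to H^1(X,A^\vee\otimes L).
\]
By Poincar\'e duality on $X$, this image is $I^\vee(-1)$, with $I$ as in Lemma \ref{coefficients}. So $I$ surjects onto $\oQp(d/2)$. By that lemma,
\[
V\otimes A^\vee(d/2)=A_\rho\otimes A^\vee\otimes H(\rho)(d/2-1)
\]
is a $\Pi$-subquotient of $\cO(X,x)\otimes\oQp$. An open subgroup of $\Pi$ acts trivially on $A_\rho\otimes A^\vee$, and this case is proved.

In general, put $k=d+2j-2\geq0$ and $e=d+k$, an even number. Let $\widetilde\rho$ be the pullback of $\rho$ to $\cM_{0,e+3}$, which is still irreducible. Cup product with the Kummer classes of the $k$ new coordinates embeds $H(\rho)(-k)$ in $H^e(\cM_{0,e+3},\widetilde\rho)$: successive residues along the zero loci of these coordinates give a left inverse. If $e\geq2$, the first case applied to $\widetilde\rho$ shows that $H(\rho)(-k+e/2-1)=H(\rho)(-j)$ appears virtually. If $e=0$, the representation in question is $\oQp(-1)$. It is contained in $H^2(\cM_{0,5},\rho')$ by Lemma \ref{tate}, and the first case applies again.
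\end{proof}

\section{Artin motives}\label{artin}

In this section $(X,x)$ is any pointed hyperbolic curve. Our goal is to remove the finite extension of $F$ implicit in Proposition \ref{virtual}. We begin with the faithfulness theorem.

\begin{thm}[Belyi, Matsumoto, Hoshi--Mochizuki]\label{faithful}
The homomorphism $G_F\to\Out(\pi)$ is injective.
\end{thm}

\begin{proof}
Its kernel $N$ is the image in $G_F$ of the centralizer of $\pi$ in $\Pi$. This centralizer acts trivially on $\cO(X,x)$. So if a representation appears virtually, some open subgroup of $N$ acts trivially on it. Let $E$ be an elliptic curve over a finite extension of $F$. By Belyi's theorem, an open subset of $E$ is a finite \'etale cover of $U$. Proposition \ref{virtual} with $d=j=1$ then shows that an open subgroup of $N$ acts trivially on $H^1(E,\bQ_p(-1))$.

Suppose that $N\neq1$, and let $k$ be the fixed field of a proper open subgroup of $N$. By Weissauer's theorem \cite[Theorem 13.9.1]{fj}, a proper finite extension of a Galois extension of a number field is Hilbertian. So $k$ is Hilbertian. Hilbert irreducibility also holds for Galois covers whose group is a compact $p$-adic Lie group \cite[\S10.6]{serre}. Applied to the Legendre family, it gives an elliptic curve over $k$ whose $p$-adic Galois image contains an open subgroup of $SL_2(\bZ_p)$. This is a contradiction.
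\end{proof}

\begin{lm}\label{stabilizers}
Let $F'/F$ be a finite extension. Every non-empty open subset $\Omega\subset\pi$ contains an element whose stabilizer in $G_F$ lies in $G_{F'}$.
\end{lm}

\begin{proof}
For a characteristic open subgroup $H\subset\pi$ with quotient $Q$, and a prime $\ell>|Q|$, write $M_\ell=H^{\mathrm{ab}}/\ell$. Every irreducible $\bF_\ell[Q]$-module $\tau$ occurs in $M_\ell$. Indeed $\Hom_Q(M_\ell,\tau)=H^1(X,\tau)$, which is non-zero because $X$ has negative Euler characteristic.

We first show that if $\sigma\in G_F$ fixes every irreducible finite representation of $\pi$ up to twist by a character, then $\sigma=1$. (Compare the treatment of normal automorphisms in \cite{jr}.) In every characteristic finite quotient of $\pi$, such a $\sigma$ preserves each conjugacy class contained in the commutator subgroup. Let $M'\subset M_\ell$ be the sum of the non-trivial isotypic components. It is a faithful $Q$-module spanned by commutators, so $\sigma v\in Qv$ for all $v\in M'$. A vector space over $\bF_\ell$ is not a union of fewer than $\ell$ proper subspaces. Hence $\sigma$ acts on $M'$ as a single element $q\in Q$. By faithfulness, it acts on $Q$ as conjugation by $q$. As $H$ is arbitrary, $\sigma$ acts on $\pi$ by an inner automorphism, and $\sigma=1$ by Theorem \ref{faithful}.

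By compactness, there are irreducible finite representations $\tau_1,\dots,\tau_r$ such that any $\sigma$ fixing all of them up to twist lies in $G_{F'}$. Choose $\gamma_0\in\Omega$ in the topological fundamental group, with non-zero homology class. Characters of finite order take every root of unity as a value on $\gamma_0$. After twisting, we may therefore assume that $\gamma_0$ has a non-zero fixed vector in each $\tau_i$.

Choose $H$ so that $\gamma_0H\subset\Omega$ and all $\tau_i$ factor through $Q$. Put $m=|Q|$, and choose distinct primes $\ell_1,\dots,\ell_r$ congruent to $1$ modulo $m$. Reduction modulo a prime above $\ell_i$ identifies the irreducible representations of $Q$ over $\bC$ and over $\bF_{\ell_i}$, compatibly with automorphisms of $Q$. Pick a non-zero $\gamma_0$-invariant vector $v_i$ in the $\tau_i$-isotypic part of $M_{\ell_i}$. For $h\in H$ we have, in $M_{\ell_i}$,
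\[
[(\gamma_0h)^m]=[\gamma_0^m]+\sum_{a=0}^{m-1}\gamma_0^{a}\cdot[h].
\]
The first term is $\gamma_0$-invariant, and the sum ranges over all $\gamma_0$-invariant vectors. Since $H$ surjects onto $\prod_iM_{\ell_i}$, there is $\gamma\in\gamma_0H$ with $[\gamma^m]=v_i$ for all $i$. If $\sigma$ fixes $\gamma$, then it fixes each $v_i$, hence each $\tau_i$, and so $\sigma\in G_{F'}$.
\end{proof}

\begin{pr}\label{artin twist}
Let $W\subset\cO(X,x)$ be a finite-dimensional $G_F$-subrepresentation, and let $A$ be a $\bQ_p$-representation of $G_F$ with finite image. Then $W\otimes A$ embeds in $\cO(X,x)$.
\end{pr}

\begin{proof}
We may assume that $A=\bQ_p[\Gal(F'/F)]^{\oplus k}$ for a finite Galois extension $F'$. The space $W$ consists of regular functions on the Zariski closure of $\pi$ in some representation. Let $H_0\subset\pi$ be a characteristic open subgroup mapping into the identity component. A non-empty open subset of a coset of $H_0$ is Zariski dense in the corresponding component. So a non-zero element of $W$ cannot vanish on an open set that meets every coset of $H_0$.

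For $c\in\pi/H_0$ and $1\leq i\leq k$, use Lemma \ref{stabilizers} to choose $\gamma_{c,i}\in c$ with stabilizer inside $G_{F'}$. We can choose these elements in distinct $G_F$-orbits. To do so, assign to each pair $(c,i)$ its own prime $\ell_{c,i}$ not dividing $[\pi:H_0]$, and require that $\gamma_{c,i}$ be the only one of them that vanishes in $\pi^{\mathrm{ab}}/\ell_{c,i}$. By compactness, their images in $\pi/H$ still have stabilizers inside $G_{F'}$ and distinct orbits, for a small characteristic open subgroup $H$.

Put $\Omega_i=\bigcup_cG_{F'}\cdot(\gamma_{c,i}H)$. The open and closed sets $\sigma\Omega_i$, for $\sigma\in\Gal(F'/F)$ and $1\leq i\leq k$, are pairwise disjoint, and each meets every coset of $H_0$. Their characteristic functions span a copy of $A$, and the multiplication map $W\otimes A\to\cO(X,x)$ is injective.
\end{proof}

\begin{cor}\label{descent}
Let $V$ be a $\bQ_p$-representation of $G_F$. Suppose that, as a representation of some open subgroup of $G_F$, the space $V\otimes\oQp$ is a subquotient of a finite direct sum of copies of $\cO(X,x)\otimes\oQp$. Then $V$ appears in $\cO(X,x)$.
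\end{cor}

\begin{proof}
Descend the coefficients to a finite extension of $\bQ_p$ and restrict scalars. We find that $V|_{G_{F'}}$ is a subquotient of $W^{\oplus k}$, for some $F'$, some $k$, and some finite-dimensional $G_F$-stable $W\subset\cO(X,x)$. Inducing to $G_F$ shows that $V$ is a subquotient of $W\otimes\bQ_p[G_F/G_{F'}]^{\oplus k}$. Now apply Proposition \ref{artin twist}.
\end{proof}

\section{The class \texorpdfstring{$\cT_F$}{T}}

A finite \'etale cover of $\cM_{0,n}$ over a finite extension $F'$ is also a cover over $F$, and its cohomology over $F$ is the induced representation. So membership in $\cT_F$ can be checked after a finite extension of $F$. We will also use that $U^k$ is stratified, according to which coordinates coincide, by copies of $\cM_{0,l+3}$ with $l\leq k$. Any product $\prod_i\cM_{0,k_i+3}$ with $\sum k_i=k$ is a union of such strata.

\begin{lm}\label{middle}
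Every irreducible $V\in\cT_F$ is a subquotient of the image of $H^d_c(Y,\bQ_p(-j))\to H^d(Y,\bQ_p(-j))$, for some $d$, $j$ and some finite \'etale $Y\to\cM_{0,d+3,F}$. In particular, $V$ is pure of weight $d+2j$.
\end{lm}

\begin{proof}
We prove by induction on $d$ that all constituents of $H^*(Y,\bQ_p)$ and $H^*_c(Y,\bQ_p)$ have this form, for $Y$ finite \'etale over $\cM_{0,d+3}$. Let $\rho$ be the direct image of $\bQ_p$ from $Y$, and let $\jmath:\cM_{0,d+3}\to\overline\cM_{0,d+3}$ be the inclusion. The boundary is a normal crossings divisor. So on each boundary stratum, the cohomology sheaves of the cone of $\jmath_!\rho\to R\jmath_*\rho$ are Tate twists of finite local systems. These strata are products of smaller moduli spaces, hence are stratified by spaces $\cM_{0,l+3}$ with $l<d$. By induction, the constituents of the kernel and cokernel of $H^i_c(Y,\bQ_p)\to H^i(Y,\bQ_p)$ have the required form. As $Y$ is smooth and affine, this map is zero for $i\neq d$. For $i=d$ its image is pure of weight $d$.
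\end{proof}

\begin{proof}[Proof of Proposition \ref{intro class}]
By Poincar\'e duality and the proof of Lemma \ref{middle}, the class $\cT_F$ is closed under duals and can equally be defined using $H^*_c$. It therefore contains the constituents of $H^*_c(Z,\bQ_p)$ whenever $Z$ is stratified by finite \'etale covers of spaces $\cM_{0,n}$. A product of two such covers is stratified in this way, which gives closure under tensor products. Representations with finite image come from $\cM_{0,3}$.

Let $C$ be a smooth curve. By Belyi's theorem, a dense open subset $C'$ is finite \'etale over $U$. The space $\Conf_m(C)$ is stratified by copies of $\Conf_k(C')$. Each of these is a union of components of the preimages of strata of $U^k$. This deals with covers of configuration spaces, and in particular with curves. Abelian varieties follow, since they are quotients of Jacobians.

Now let $Y$ be a scheme finite \'etale over the stack $\cM_{g,n}$. Let $\mathcal H$ be the Hurwitz space of simply branched covers of $\bP^1$ of genus $g$ and large degree, with ordered branch points and with $n$ marked points lying over distinct unbranched points. It is finite \'etale over some $\cM_{0,m}$ and dominates $\cM_{g,n}$. Let $\overline Z$ be the normalization of $\overline\cM_{0,m}$ in $\mathcal H\times_{\cM_{g,n}}Y$. By Abhyankar's lemma, the reduced preimage in $\overline Z$ of each stratum of $\overline\cM_{0,m}$ is finite \'etale over that stratum.

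The theory of admissible covers \cite{harris-mumford} gives a morphism from $\overline Z$ to the coarse space of $\overline\cM_{g,n}$, and the topological type of the stable curve is locally constant on each stratum. So the locus $Z\subset\overline Z$ where this curve is smooth is a union of components of strata. Since $Z$ is normal, it maps to $Y$, and this map is projective and surjective. As $Y$ is smooth, $H^*_c(Y,\bQ_p)\to H^*_c(Z,\bQ_p)$ is injective. This proves the assertion for $Y$.

Finally, the representations attached to eigenforms of weight at least $2$ occur in the cohomology of fiber powers of universal elliptic curves \cite{deligne-modular}. These fiber powers are stratified by finite \'etale covers of spaces $\cM_{1,n}$. In weight $1$ the representations have finite image.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
(iii) After extending $F$ and the coefficients, $H^d(Y,\bQ_p(-j))$ becomes a direct sum of representations $H^d(\cM_{0,d+3},\rho)(-j)$ with $\rho$ finite and geometrically irreducible. These appear virtually by Proposition \ref{virtual}, so Corollary \ref{descent} applies.

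(i) By Corollary \ref{descent}, the representations that appear are closed under direct sums. For irreducible $V$ of weight at least $2$, combine (iii) with Lemma \ref{middle}. For representations with finite image, take $W$ to be the constant functions in Proposition \ref{artin twist}.

(ii) Let $x$ be supported at the cusp $c$. By Lemma \ref{covers} and Corollary \ref{descent}, we may extend $F$ and replace $X$ by a finite \'etale cover, lifting $x$. We will arrange that $\cO(X,x)(2)$ embeds in $\cO(X,x)$. This suffices, because $V(-2k)$ appears for large $k$ by (i).

We may assume that $\oX$ has a connected \'etale double cover $C$. For $y\in X$, consider the double covers of $C$ branched at the four points above $y$ and $c$. They form a family of smooth proper curves over a finite \'etale cover of $X$, by the Kodaira--Parshin construction. As $y$ tends to $c$, they degenerate to an \'etale double cover of $C$ with two pairs of points glued. The dual graph has two edges and at most two vertices, so it contains a cycle. Hence the local monodromy on $H^1$ of the fibers has infinite order. The Zariski closure $G$ of the geometric monodromy on $H^1$ has semi-simple identity component \cite[4.2.9]{hodge2}.

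After passing to a cover, we thus have a local system on $X$ for which $G$ is connected and semi-simple, and whose local monodromy at the cusp supporting $x$ is $\exp N$ with $N\neq0$ nilpotent. Consider the function
\[
\varphi(\gamma)=\Tr(\gamma N\gamma^{-1}N).
\]
As $x$ is tangential, $G_F$ acts on $N$ through the cyclotomic character, so $\varphi$ spans a copy of $\bQ_p(2)$ in $\cO(X,x)$. As a function on $G$, it is non-zero at the Weyl element of an $\mathfrak{sl}_2$-triple containing $N$. Since $G$ is connected, $\varphi$ does not vanish on any non-empty open subset of $\pi$. Multiplication by $\varphi$ is therefore the required embedding.
\end{proof}

\section{Variants and questions}\label{questions}

\subsection{All geometric representations}
The class $\cT_F$ does not depend on $X$. So Petrov's theorem would extend, up to Tate twist, to all hyperbolic curves at once if the following question had a positive answer.

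\begin{question}
Does every semi-simple representation of $G_F$ coming from geometry belong to $\cT_F$?
\end{question}

The answer is yes, by induction on dimension, if every variety over $\overline\bQ$ is rationally dominated by a finite \'etale cover of some $\cM_{0,n}$ of the same dimension. This would be a higher-dimensional form of Belyi's theorem, closely related to a problem of Paranjape \cite[Problem 2]{paranjape}.

\subsection{Weight one}
The bound $2$ in Theorem \ref{main}(i) comes from the two extensions in the proof of Proposition \ref{virtual}, one on each side of the irreducible local system $S$. If $X$ is universal, then $H^1$ of every abelian variety appears with no twist, because it occurs in $H^1$ of a finite \'etale cover. The following is thus a weak form of the problem of Bogomolov and Tschinkel.

\begin{question}
Let $X$ be a proper hyperbolic curve. Does $H^1(A_{\oF},\bQ_p)$ appear in $\cO(X,x)$ for every abelian variety $A$ over $F$?
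\end{question}

\end{document}
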